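\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bg}{\bar g}
\newcommand{\bd}{\bar\delta}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}

\title[Stability of spacetime and quasi-local mass]{Stability of the spacetime positive mass theorem and of the Wang--Yau quasi-local energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
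\subjclass[2020]{53C20, 53C50, 83C99}

\begin{document}

\begin{abstract}
We prove that the positive mass theorem for initial data sets is stable, and that the same is true of its quasi-local versions due to Liu--Yau and Wang--Yau. No symmetry, graphical structure, or bound on the curvature or second fundamental form is assumed.

In dimensions $3\le n\le 7$, if the rest mass $\sqrt{E^2-|P|^2}$ is small, then outside a region of small boundary area the data are close to an entire spacelike hypersurface of Minkowski space. The estimates are Lorentz invariant and their constants depend only on $n$. Compact three-dimensional data whose Wang--Yau energy tends to zero subconverge, after a similar excision and in the Federer--Fleming flat distance, to an achronal hypersurface spanning the reference surface.
\end{abstract}

\maketitle

\section{Introduction}

An isolated gravitating system at a moment of time is described by an asymptotically flat initial data set $(M,g,k)$. Under the dominant energy condition its ADM energy and momentum satisfy $E\ge|P|$, and $E=0$ only for slices of Minkowski space \cite{SY79,SY81,Witten,E13,EHLS}. There are parallel statements for bounded regions. Shi and Tam \cite{ST} treated the Brown--York mass when $k=0$, and Liu--Yau \cite{LY} and Wang--Yau \cite{WY} treated general $k$. Each of these theorems raises a stability question: \emph{must data of small mass be close to a slice of Minkowski space?}

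Small mass does not prevent deep thin wells, nor arbitrary geometry behind a small horizon. For this reason Huisken and Ilmanen \cite{HI} proposed to discard a region of small boundary area before comparing with the model.

When $k=0$ the problem is now well understood. Spherically symmetric manifolds were studied by Lee and Sormani \cite{LS}, and Euclidean graphs by Huang, Lee and Sormani \cite{HL,HLS}. Dong and Song \cite{DS} proved stability after excision for all asymptotically flat three-manifolds, and Wang and Zhang \cite{WZ} extended this to every dimension. We refer to \cite{Sormani} for a survey. The quasi-local problem was taken up by Alaee, Cabrera Pacheco and McCormick \cite{ACM}. They showed that certain compact Euclidean graphs with small Brown--York mass are close to a flat domain in the Federer--Fleming distance.

Much less is known when $k\neq0$. The model is then not a single manifold, since every slice of Minkowski space has zero mass, and such slices may degenerate to null hypersurfaces. Bryden, Khuri and Sormani \cite{BKS} formulated the problem in terms of the Jang metric and solved it in spherical symmetry. We know of no stability theorem for general initial data, either global or quasi-local.

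In this article we prove both. We first state the results in simplified form. The precise statements are Theorems \ref{thm-global} and \ref{thm-ql}.

\begin{thm}\label{thm-intro1}
Let $(M_j,g_j,k_j)$ be asymptotically flat initial data sets of dimension $3\le n\le7$ satisfying the dominant energy condition, with $E_j^2-|P_j|^2\to0$. After the removal of regions whose boundary areas tend to zero, $M_j$ embeds into an entire spacelike graph in $\R^{n,1}$, omitting a set whose volume and boundary area tend to zero. The error in the metric tends to zero uniformly. The error in the second fundamental form, normalized by the Lorentz factor, tends to zero in $L^2$.
\end{thm}

\begin{thm}\label{thm-intro2}
Let $\Sigma\subset\R^{3,1}$ be a spacelike sphere lying over the boundary of a strictly convex body $U\subset\R^3$. Let $(\Omega_j,g_j,k_j)$ be compact initial data sets satisfying the dominant energy condition, with untrapped boundary isometric to $\Sigma$. Suppose that $\Sigma$ is an admissible reference surface and that the Wang--Yau energies tend to zero. Then the same conclusions hold over $U$, and a subsequence of the images converges in the flat distance to an achronal graph over $U$ spanning $\Sigma$. If $\Sigma\subset\{0\}\times\R^3$, which is the case of the Liu--Yau mass, then admissibility is not needed.
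\end{thm}

We stress that $E_j$ need not be small, or even bounded, in Theorem \ref{thm-intro1}. Horizons are allowed there and in the Liu--Yau case. For $k_j=0$, Theorem \ref{thm-intro2} gives the flat and volume convergence of \cite{ACM}, after excision, without the graphical hypothesis.

Errors are measured in the Euclidean metric of the time slices of a Minkowski frame, which dominates $g_j$ up to a factor close to $1$. As in \cite{BKS}, this is what keeps the estimates meaningful for nearly null slices. We do not prove intrinsic flat convergence of the unexcised manifolds, and we make no statement about Cauchy developments. The bound $n\le7$ comes from the regularity theory of Jang's equation.

Our proof starts from the reduction of Schoen and Yau \cite{SY81}, and in the compact case from the gluing of \cite{ST,Miao,LY,WY}. Excision along a level set of a function measuring the distortion of almost Euclidean coordinates is the idea of Dong and Song \cite{DS}. The use of minimal graphs and the conformal Laplacian to construct such coordinates is due to Wang and Zhang \cite{WZ}. We give our own proofs of the versions we need.

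Three further steps are required. First, we solve Jang's equation with \emph{linear growth} at infinity and show that the resulting energy is the one seen by a boosted observer. This is what replaces $E$ by the rest mass. Second, we show that after a further excision the image lies in a globally spacelike graph, and not merely a locally spacelike one. Third, we identify the region filled by the image of a compact data set.

The article is organized as follows. Section \ref{S2} contains the definitions, the results we quote, and the solution of Jang's equation with linear growth. In Section \ref{S3} we derive integral estimates from the energy. Section \ref{S4} converts them into area and volume estimates. The main results are proved in Section \ref{S5}.

\section{The Wang--Yau energy and Jang graphs}\label{S2}

Throughout, $3\le n\le7$, and manifolds and metrics are smooth. Manifolds are connected and oriented. We write $\delta$ and $\eta$ for the Euclidean and Minkowski metrics, and put
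\[
b_n=2(n-1)\omega_{n-1},\qquad c_n=\frac{4(n-1)}{n-2},
\]
where $\omega_{n-1}$ is the area of the unit sphere. The mean curvature of a boundary is $H=\dv\nu$, where $\nu$ points out of the manifold. For an initial data set $(M,g,k)$ let
\[
2\mu=R_g+(\tr k)^2-|k|^2,\qquad J=\dv\big(k-(\tr k)g\big).
\]
The \emph{dominant energy condition} is $\mu\ge|J|$. It is \emph{strict} if $\mu>|J|$.

\begin{definition}
A complete initial data set is \emph{asymptotically flat} if it has one end, with coordinates in which $g-\delta\in C^{2,\alpha}_{-q}$, $k\in C^{1,\alpha}_{-1-q}$ and $\mu,J\in C^{0,\alpha}_{-n-q_0}$. Here $q>\frac{n-2}2$ and $q_0>0$, and $C^{l,\alpha}_{s}$ is the weighted H\"older space of growth $r^s$. We take $q<n-2$ and $q\notin\mathbb Z$. A compact boundary is allowed only where this is stated. The ADM energy and momentum are given by
\[
b_nE=\lim_{r\to\infty}\int_{S_r}(\p_jg_{ij}-\p_ig_{jj})\nu^i,\qquad
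b_nP_i=2\lim_{r\to\infty}\int_{S_r}\big(k_{ij}-(\tr k)g_{ij}\big)\nu^j .
\]
When $k=0$ we write $m(g)$ for $E$.
\end{definition}

We use the Riemannian positive mass theorem \cite{SY79,Schoen} in the following form: if $R_g\ge0$ and the boundary is empty or compact with $H\ge0$, then $m(g)\ge0$. The case with boundary follows by doubling and \cite{Miao}.

Given a function $f$, set
\[
\bg=g+df^2,\quad W=\sqrt{1+|df|_g^2},\quad v=\frac{\nabla f}{W},\quad h=\frac{\nabla^2f}{W},\quad \J(f)=\tr_{\bg}(h-k).
\]
Note that $|df|_{\bg}<1$, $dV_{\bg}=W\,dV_g$ and $\nabla^2_{\bg}f=h/W$. Jang's equation is $\J(f)=0$. Its solutions satisfy the Schoen--Yau identity \cite{SY81} (see also \cite{BK})
\begin{equation}\label{eq-SY}
R_{\bg}=Q+2|X|^2_{\bg}-2\dv_{\bg}X,
\end{equation}
where $X=(h-k)(v,\cdot)$ and $Q=2(\mu-J(v))+|h-k|_{\bg}^2$. The dominant energy condition gives $Q\ge|h-k|^2_{\bg}$.

On a boundary component $\Sigma$ let $\HH=\bar H-X(\bar\nu)$, where bars refer to $\bg$. Suppose $f$ is constant on $\Sigma$. Then $\bar H=H/W$, and the equation gives $X(\bar\nu)=-f_\nu(Hf_\nu/W-\tr_\Sigma k)$. Hence, if $H>|\tr_\Sigma k|$,
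\begin{equation}\label{eq-bdry}
\HH=WH-f_\nu\tr_\Sigma k\ \ge\ \sqrt{H^2-(\tr_\Sigma k)^2}\ >0 .
\end{equation}
We call a boundary with $H>|\tr_\Sigma k|$ \emph{untrapped}.

The next theorem collects the standard existence theory. See \cite{SY81}, \cite[\S3]{AEM} and \cite{E09,E13}.

\begin{thm}\label{thm-Jang}
\begin{enumerate}[(a)]
\item Let $(\Omega,g,k)$ be compact with untrapped boundary, and let $\tau\in C^\infty(\p\Omega)$. For all small $\lambda>0$ there is a smooth solution of $\J(f)=\lambda f$ with $f=\tau$ on $\p\Omega$. It satisfies $|\lambda f|\le\max(\sup|\tr k|,\lambda\sup|\tau|)$. Near $\p\Omega$, all its derivatives are bounded independently of $\lambda$.
\item Let $f_j$ be such solutions on $M$, or on domains exhausting $M$, with $\lambda_j\to0$ and $\lambda_jf_j$ uniformly bounded. Suppose they are locally uniformly bounded on a nonempty connected open set $N'$ with compact complement. Then a subsequence converges smoothly, on a connected open set $N\supset N'$, to a solution of $\J(f)=0$ for which $\bg$ is complete. Besides the end of $M$, if any, $N$ has finitely many ends. On each of them the graph of $f$ is smoothly asymptotic to a half-cylinder in $M\times\R$ over a closed hypersurface of $M$.
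\end{enumerate}
\end{thm}

We turn to quasi-local energy, where $n=3$. Let $(\Omega,g,k)$ be compact, with untrapped boundary $(\Sigma,\sigma)$ a sphere, and put $|\vec H|=\sqrt{H^2-(\tr_\Sigma k)^2}$. Let $\tau$ be a function on $\Sigma$ such that $\hat\sigma=\sigma+d\tau^2$ has positive Gauss curvature. Then $(\Sigma,\hat\sigma)$ is isometric to the boundary of a convex body $U\subset\R^3$, with mean curvature $\hat H$. The graph of $\tau$ over $\p U$ is an isometric copy of $(\Sigma,\sigma)$ in $\R^{3,1}$, called the \emph{reference surface}. The Wang--Yau energy $E_{WY}(\tau)$ is defined by
\[
8\pi E_{WY}(\tau)=\int_{\p U}\hat H-\int_\Sigma\Big(\sqrt{1+|\nabla\tau|^2}\,|\vec H|\cosh\theta-\nabla\tau\cdot\nabla\theta-\alpha_{\vec H}(\nabla\tau)\Big).
\]
Here $\sinh\theta=-\Delta\tau/(|\vec H|\sqrt{1+|\nabla\tau|^2})$, and $\alpha_{\vec H}$ is the normal connection form in the mean curvature gauge. For $\tau=0$ this is the Liu--Yau mass. If also $k=0$, it is the Brown--York mass.

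Following \cite{WY}, $\tau$ is \emph{admissible} if Jang's equation has a smooth solution on $\Omega$ with boundary value $\tau$ and $\HH>0$. All that we need from \cite[\S\S2--4]{WY} is that then
\begin{equation}\label{eq-WY}
\int_{\p U}(\hat H-\HH)\ \le\ 8\pi E_{WY}(\tau).
\end{equation}
For $\tau=0$, this inequality and $\HH>0$ follow from \eqref{eq-bdry}, even if the solution blows up in the interior.

\begin{thm}[\cite{ST}]\label{thm-ST}
Write the Euclidean metric on $\R^3\setminus U$ as $dr^2+\hat\sigma_r$, where $r$ is the distance to $U$. Let $K_r$ be the Gauss curvature of $\hat\sigma_r$. For every smooth $\HH>0$ on $\p U$ there is a function $u>0$ such that $g_u=u^2dr^2+\hat\sigma_r$ is scalar-flat and asymptotically flat, and $\p U$ has mean curvature $\HH$ with respect to the direction $\p_r$. Moreover
\begin{equation}\label{eq-ST}
8\pi m(g_u)+\int_{\R^3\setminus U}K_r\,\frac{(u-1)^2}{u}\,dx=\int_{\p U}(\hat H-\HH).
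\end{equation}
\end{thm}

Our first result provides a solution of Jang's equation adapted to any asymptotic observer.

\begin{prop}\label{prop-boost}
Let $(M,g,k)$ be asymptotically flat and let $a\in\R^n$. There is a solution $f$ of Jang's equation as in Theorem \ref{thm-Jang}(b), defined on a set $N$ containing a neighborhood of infinity, with
\[
f-a\cdot x\in C^{3,\alpha}_{1-q}.
\]
If $k=0$, then $N=M$. In that case $M$ may have a compact boundary with $H>0$, and $f=0$ on it.
\end{prop}

\begin{proof}
Let $\bd=\delta+a\otimes a$ and $\rho=|x|_{\bd}$. Constants in this proof depend on the data and on $a$.

\emph{Step 1: a solution near infinity.} As $R\to\infty$, the rescaled data $(g(Rx),Rk(Rx))$ on $\{|x|\ge1\}$ tend to $(\delta,0)$ in $C^{2,\alpha}_{-q}\times C^{1,\alpha}_{-1-q}$. At $(\delta,0)$ and $w=0$, the linearization of $w\mapsto W\J(a\cdot x+w)$ is $\Delta_{\bd}:C^{3,\alpha}_{1-q}\to C^{1,\alpha}_{-1-q}$. This has a bounded right inverse because $q\notin\mathbb Z$. The implicit function theorem gives a solution $f_0$ of Jang's equation near infinity with $f_0-a\cdot x\in C^{3,\alpha}_{1-q}$.

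\emph{Step 2: barriers.} Consider $f=f_0\pm b(\rho)$, where $s=-b'>0$ solves $\rho s'=-\kappa(s)s$ for a function $\kappa>0$ to be chosen. The expression $\bg^{ij}(\nabla_{ij}f_0-Wk_{ij})$, viewed as a function of $df$, vanishes at $df_0$ and has Lipschitz constant $O(\rho^{-1-q})$. Therefore
\begin{equation}\label{eq-barrier}
\pm W\J(f_0\pm b)\le\frac s\rho\Big(\kappa(s)\,\bg^{ij}\rho_i\rho_j-\rho\,\bg^{ij}\p_{ij}\rho+C\rho^{-q}\Big).
\end{equation}
For large $\rho$ we have three facts.
\begin{itemize}
\item $\rho\,\bg^{ij}\p_{ij}\rho\ge c_0>0$ for all $s$. Indeed, each of the two matrices dominates a fixed multiple of an orthogonal projection of rank $n-1$, and $n\ge3$.
\item $\bg^{ij}\rho_i\rho_j=W^{-2}\big(|d\rho|^2+|df_0\wedge d\rho|^2\big)\le C_0/(1+s^2)$.
\item As $s\to0$ and $\rho\to\infty$, $\bg^{ij}\rho_i\rho_j\to1$ and $\rho\,\bg^{ij}\p_{ij}\rho\to n-1$.
\end{itemize}
By the third fact there is $s_0>0$ such that the first two terms in the parentheses of \eqref{eq-barrier} sum to at most $-\frac14$ when $s\le s_0$ and $\kappa\le n-\frac32$. Choose a smooth $\kappa>0$ with $\kappa\le n-\frac32$ on $[0,s_0]$, with equality near $0$, and with $\kappa\le c_0(1+s^2)/(2C_0)$ on $[s_0,\infty)$, with equality for large $s$. For $\rho>R$ define $s$ and $b$ by
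\[
\log\frac\rho R=\int_s^\infty\frac{dt}{t\,\kappa(t)},\qquad b(\rho)=\int_\rho^\infty s .
\]
Then $s$ is comparable to $(\rho-R)^{-1/2}$ near $R$, and to $\rho^{3/2-n}$ near infinity. So $b$ is bounded and positive, $b'(R)=-\infty$, and $b=O(\rho^{5/2-n})$. If $R$ is large, \eqref{eq-barrier} gives $\pm\J(f_0\pm b)\le-cs/(W\rho)$ on $\{\rho>R\}$, with $c>0$.

\emph{Step 3: the limit.} Let $M_j$ be the region enclosed by $\{\rho=j\}$. Its boundary is untrapped for large $j$. Solve $\J(f_j)=\lambda_jf_j$ on $M_j$, with $f_j=f_0$ on $\{\rho=j\}$ and $f_j=0$ on $\p M$. Take $\lambda_j\le j^{-2}$ so small that $\lambda_j|f_0\pm b|<|\J(f_0\pm b)|$ on $\{R<\rho\le j\}$.

Consider the maximum of $f_j-f_0-b$ on $\{R\le\rho\le j\}$. It is not attained at $\rho=R$, because $b'(R)=-\infty$. The function is negative at $\rho=j$. At an interior maximum, $\lambda_jf_j\le\J(f_0+b)<\lambda_j(f_0+b)$. Thus $f_j\le f_0+b$, and likewise $f_j\ge f_0-b$. Theorem \ref{thm-Jang}(b) now gives $N$ and $f$, with $|f-f_0|\le b$.

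The interior gradient estimate \cite{E09}, applied on rescaled balls, bounds $|df|$ near infinity. Then $f-f_0$ solves a uniformly elliptic linear equation, and Schauder theory gives $f-f_0\in C^{3,\alpha}_{5/2-n}\subset C^{3,\alpha}_{1-q}$. If $k=0$, the maximum principle also bounds $f_j$ on the region enclosed by $\{\rho=R\}$, so $N=M$.
\end{proof}

In linear coordinates that make $\bd$ Euclidean, $\bg-\delta\in C^{2,\alpha}_{-q}$ and $X\in C^{1,\alpha}_{-1-q}$. In these coordinates define the \emph{energy} $\E(\bg,X)$ by
\begin{equation}\label{eq-energy}
b_n\,\E(\bg,X)=\lim_{r\to\infty}\int_{S_r}\big(\p_j\bg_{ij}-\p_i\bg_{jj}+2X_i\big)\nu^i .
\end{equation}
The limit exists whenever $R_{\bg}+2\dv X$ is integrable near infinity, which holds here by \eqref{eq-SY}.

\begin{lemma}\label{lem-energy}
For the solution of Proposition \ref{prop-boost}, $\E(\bg,X)=\sqrt{1+|a|^2}\,E-a\cdot P$.
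\end{lemma}

\begin{proof}
We work in the original coordinates. Let $e=g-\delta$, $w=f-a\cdot x$ and $W_0=\sqrt{1+|a|^2}$. In this proof $v$ is the constant vector $a/W_0$, and a subscript $v$ denotes contraction with it. Then $\bd^{ij}=\delta^{ij}-v^iv^j$ and $\det\bd=W_0^2$. Write $\simeq$ for equality up to terms $O(r^{-1-2q})$ and terms $\p_jA^{ij}$ with $A$ antisymmetric. Neither kind contributes to the flux at infinity.

The quantity $b_n\E$ is $W_0$ times the Euclidean flux of $Y^i+2X^i$, where
\[
Y^i=(\bd^{ik}\bd^{jl}-\bd^{ij}\bd^{kl})\,\p_j\bg_{kl}.
\]
Up to quadratic terms, $\bg-\bd=e+a\otimes dw+dw\otimes a$. The last two terms form a Lie derivative of $\bd$, so they contribute an antisymmetric divergence. Expanding the rest gives
\[
Y^i\simeq(\p_je_{ij}-\p_i\tr e)-\p_ve_{iv}-v_i\p_je_{jv}+\p_ie_{vv}+v_i\p_v\tr e .
\]
Since $\J(f)=0$, we may replace $X^i$ by $X^i-v^i\J(f)$. Every symmetric $A$ satisfies $\bd^{ij}A_{jv}-v^i\bd^{jl}A_{jl}=A_{iv}-v_i\tr A$. We apply this to the linear part of $h-k$, which is $W_0^{-1}\p^2w-v_m\Gamma^m-k$. The term in $w$ gives a multiple of $\p_j(v_j\p_iw-v_i\p_jw)$. The other two give
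\[
2X^i\simeq-\p_ie_{vv}+2v_i\p_je_{jv}-v_i\p_v\tr e-2(k_{iv}-v_i\tr k).
\]
Adding, and using $v_i\p_je_{jv}-\p_ve_{iv}=\p_j(v_ie_{jv}-v_je_{iv})$, we obtain
\[
Y^i+2X^i\simeq(\p_je_{ij}-\p_i\tr e)-2(k_{ij}-\tr k\,\delta_{ij})v^j .
\]
The flux of the right side is $b_n(E-v\cdot P)$. This holds over ellipsoids as well as spheres, because $\mu$ and $J$ are integrable.
\end{proof}

\section{Energy estimates}\label{S3}

The global and quasi-local problems both lead to the following structure.

\begin{definition}\label{def-reduced}
Let $(N,\bg)$ be complete, with compact (possibly empty) boundary and one end, on which $\bg-\delta\in C^{2,\alpha}_{-q}$. Let $X\in C^{1,\alpha}_{-1-q}$ be a vector field on the end, with $R_{\bg}+2\dv X$ integrable there. Let $Q\ge0$ be bounded and measurable, and let $\beta\ge0$ be a constant. A \emph{test function} is a Lipschitz function $\phi$ with $|\phi-\phi_\infty|+r|\nabla\phi|=O(r^{-q})$ for some constant $\phi_\infty$. With $N_r$ the region enclosed by $S_r$, set
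\[
B(\phi)=\lim_{r\to\infty}\Big(\int_{N_r}\big(c_n|\nabla\phi|^2+R_{\bg}\phi^2\big)+2\int_{S_r}\langle X,\nu\rangle\phi^2\Big)+2\int_{\p N}(H-\beta)\phi^2 .
\]
We say that $(N,\bg,X,Q,\beta)$ is \emph{reduced with energy at most $\fe$} if every test function satisfies
\begin{equation}\label{eq-reduced}
B(\phi)+b_n\big(\fe-\E(\bg,X)\big)\phi_\infty^2\ \ge\ \frac12\int_N\big(|\nabla\phi|^2+Q\phi^2\big).
\end{equation}
\end{definition}

The source of this inequality is \eqref{eq-SY}. On a compact domain $D$ in a Jang graph, integration by parts gives
\begin{equation}\label{eq-parts}
\begin{split}
\int_D\big(c_n|\nabla\phi|^2+R_{\bg}\phi^2\big)&+2\int_{\p D}\langle X,\nu\rangle\phi^2\\
&=\int_D\big((c_n-2)|\nabla\phi|^2+2|\nabla\phi+\phi X|^2+Q\phi^2\big),
\end{split}
\end{equation}
and $c_n>4$. The next lemma shows that cylindrical ends can be cut off.

\begin{lemma}\label{lem-cyl}
Let $(N,\bg)$ be a Jang graph as in Theorem \ref{thm-Jang}(b), for data satisfying the dominant energy condition. If there are cylindrical ends, suppose the condition is strict. Let $N_L$ be obtained by truncating these ends at height $L$, and let $\p_L$ be the new boundary. Let $S$ be either $\p M$, if $M$ is compact, or $S_r$, with a limit $r\to\infty$ understood. Then there are $L$ and $\beta>0$ such that every test function satisfies
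\[
\int_{N_L}\big(c_n|\nabla\phi|^2+R_{\bg}\phi^2\big)+2\int_S\langle X,\nu\rangle\phi^2+2\int_{\p_L}(H-\beta)\phi^2\ge\int_{N_L}\Big(|\nabla\phi|^2+\frac Q2\phi^2\Big).
\]
\end{lemma}

\begin{proof}
Without cylindrical ends this is \eqref{eq-parts}. Otherwise let $s$ be the height along these ends, and put
\[
I(\phi)=\int\Big((c_n-1)|\nabla\phi|^2+\big(R_{\bg}-\tfrac12Q\big)\phi^2\Big).
\]
The ends project into a compact subset of $M$, so $Q\ge2\lambda_0$ on them for some $\lambda_0>0$. By \eqref{eq-parts}, $I(\phi)\ge\int(|\nabla\phi|^2+\lambda_0\phi^2)$ for $\phi$ compactly supported in an end.

As $s\to\infty$, the metric converges smoothly to a product and $Q$ converges to a function independent of $s$. The inequality passes to the limiting cylinder. By even reflection, it also holds on a half-cylinder for functions that need not vanish on the boundary. Moreover $H\to0$ on the cross-sections. By the trace inequality there are therefore $s_0$ and $\beta>0$ such that
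\[
I(\phi)+2\int_{\p_L}(H-\beta)\phi^2\ge\frac{\lambda_0}2\int\phi^2
\]
for all $L>s_0+1$ and all $\phi$ supported in $\{s_0\le s\le L\}$.

Choose $\chi_1^2+\chi_2^2=1$, with $\chi_2$ supported in $\{s\ge s_0\}$, $\chi_2=1$ on $\{s\ge s_0+\ell\}$, and $|\nabla\chi_i|\le C/\ell$. Take $L=s_0+\ell+1$. Then
\[
I(\phi)=I(\chi_1\phi)+I(\chi_2\phi)-(c_n-1)\int\big(|\nabla\chi_1|^2+|\nabla\chi_2|^2\big)\phi^2 .
\]
Apply \eqref{eq-parts} to $\chi_1\phi$ and the previous inequality to $\chi_2\phi$. The sum of $I(\phi)$ and the two boundary terms is then at least $(\lambda_0/2-C\ell^{-2})\int_{\{s\ge s_0\}}\phi^2$. This is non-negative for large $\ell$.
\end{proof}

\begin{lemma}\label{lem-conf}
Let $(N,\bg,X,Q,\beta)$ be reduced with energy at most $\fe$. There is $\varphi>0$ with $\varphi-1\in C^{2,\alpha}_{-q}$ such that $\gamma=\varphi^{4/(n-2)}\bg$ is scalar-flat and has boundary mean curvature $\beta\varphi^{-2/(n-2)}$. Moreover $m(\gamma)\ge0$ and
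\[
b_nm(\gamma)+\frac12\int_N\big(|\nabla\varphi|^2+Q\varphi^2\big)\le b_n\fe .
\]
\end{lemma}

\begin{proof}
We solve $-c_n\Delta\varphi+R_{\bg}\varphi=0$ with $\frac{c_n}2\p_\nu\varphi+(H-\beta)\varphi=0$ on $\p N$. This problem is Fredholm of index zero on $C^{2,\alpha}_{-q}$. An element $\phi$ of its kernel has $B(\phi)=0$ and $\phi_\infty=0$, so it vanishes by \eqref{eq-reduced}. Hence there is a solution with $\varphi-1\in C^{2,\alpha}_{-q}$. Its negative part has compact support and $B=0$, so it vanishes too. The strong maximum principle and Hopf's lemma give $\varphi>0$.

Multiplying the equation by $\varphi$ and integrating, we find
\[
B(\varphi)=\lim_{r\to\infty}\int_{S_r}\big(c_n\p_\nu\varphi+2\langle X,\nu\rangle\big).
\]
On the other hand,
\[
b_nm(\gamma)=\lim_{r\to\infty}\int_{S_r}\big((\p_j\bg_{ij}-\p_i\bg_{jj})\nu^i-c_n\p_\nu\varphi\big)=b_n\E(\bg,X)-B(\varphi).
\]
The estimate now follows from \eqref{eq-reduced}, and $m(\gamma)\ge0$ from the positive mass theorem.
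\end{proof}

To construct coordinates we apply Proposition \ref{prop-boost} and Lemma \ref{lem-conf} a second time, now with $k=0$. From here until the end of Section \ref{S4}, $C$ depends only on $n$.

\begin{lemma}\label{lem-coord}
Let $(N,\bg,X,Q,\beta)$ be reduced with energy at most $\fe$, with $\beta>0$. There are a smooth map $w:N\to\R^n$ and a function $\zeta\ge0$, with $\zeta^2$ smooth, such that:
\begin{enumerate}[(i)]
\item $w-x\in C^{3,\alpha}_{1-q}$, $\zeta\to0$ at infinity, and $\zeta\ge1$ on $\p N$;
\item on $\{\zeta<\frac12\}$, $w$ is a local diffeomorphism, $w^*\delta$ and $\bg$ are uniformly equivalent, and $|w^*\delta-\bg|\le C\zeta\,\bg$;
\item $\displaystyle\int_{\{\zeta<1/2\}}\big(|\nabla\zeta|^2+|\nabla^2w|^2+Q\big)\,dV_{\bg}\le C\fe$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ and $\gamma$ be given by Lemma \ref{lem-conf}. Apply Proposition \ref{prop-boost} to $(N,\gamma,0)$, with $a$ the $i$th coordinate vector. This gives a solution $w^i$ of the minimal surface equation on $N$ that vanishes on $\p N$. Let $\gamma_i=\gamma+(dw^i)^2$, and let $h_i$ and $X_i$ be the associated tensors.

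By \eqref{eq-bdry}, \eqref{eq-parts} and Lemma \ref{lem-energy}, $(N,\gamma_i,X_i,|h_i|_{\gamma_i}^2,0)$ is reduced with energy at most $\sqrt2\,m(\gamma)$, and $m(\gamma)\le\fe$. So Lemma \ref{lem-conf} gives functions $\psi_i\to1$ with
\[
\int_N\big(|\nabla\psi_i|^2_{\gamma_i}+|h_i|_{\gamma_i}^2\psi_i^2\big)\,dV_{\gamma_i}\le C\fe .
\]
Define
\[
\zeta^2=\sum_{i,j}\big(\gamma(dw^i,dw^j)-\delta^{ij}\big)^2+(\varphi-1)^2+\sum_i(\psi_i-1)^2 .
\]
On $\p N$ the rank of $dw$ is at most one, so $\zeta\ge1$ there. The rest of (i), and (ii), are immediate.

On $\{\zeta<\frac12\}$ the metrics $\bg$, $\gamma$ and $\gamma_i$ are uniformly equivalent, $\varphi,\psi_i\in(\frac12,\frac32)$, and $|\nabla^2_\gamma w^i|\le C|h_i|$. Hence $|\nabla\zeta|$ and $|\nabla^2_{\bg}w|$ are at most $C\big(|\nabla\varphi|+\sum_i(|h_i|+|\nabla\psi_i|)\big)$. This gives (iii).
\end{proof}

\section{Area and volume estimates}\label{S4}

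We keep the notation of Lemma \ref{lem-coord}, with $\fe>0$, and write $|\cdot|$ for $(n-1)$-dimensional area. For $0<t<\frac12$ let $G_t$ be the component of $\{\zeta<t\}$ containing a neighborhood of infinity. If $t$ is a regular value, then $\p G_t$ is a closed hypersurface disjoint from $\p N$.

\begin{lemma}\label{lem-level}
For $0<\e<\frac12$ there is a regular value $t\in(\e/2,\e)$ with
\[
|\p G_t|\le C(\e^{-2}\fe)^{\frac{n-1}{n-2}} .
\]
\end{lemma}

\begin{proof}
Let $n_t(y)$ be the number of preimages of $y$ in $G_t$ under $w$. It equals $1$ for large $|y|$. Put
\[
V(t)=\int_{\R^n}(n_t-1)\,dy,\qquad e(t)=\int_{G_t}|\nabla\zeta|^2,\qquad A(t)=|\p G_t| .
\]
Both $V$ and $e$ are non-decreasing. Let $t$ be a regular value. On the connected set $\overline G_t$, the map $w$ is a proper local diffeomorphism with Jacobian of one sign. So the total variation of $n_t$ is at most $CA(t)$. Since $n_t-1$ is integer valued, the Sobolev inequality gives
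\[
|V(t)|\le\int|n_t-1|^{\frac n{n-1}}\le CA(t)^{\frac n{n-1}} .
\]
The coarea formula and the Cauchy--Schwarz inequality give $A(t)^2\le CV'(t)e'(t)$.

Let $A_0$ be the infimum of $A$ over the regular values in $(\e/2,\e)$. We may assume $A_0>0$. Then $\max(A_0,|V|^{(n-1)/n})^2\le CV'e'$ almost everywhere in this interval. Taking square roots and integrating,
\[
\e^2\le C\,e(\e)\int_{\R}\frac{dV}{\max\big(A_0,|V|^{(n-1)/n}\big)^2}\le C\fe\,A_0^{-\frac{n-2}{n-1}} .\qedhere
\]
\end{proof}

A function with small gradient on an exterior domain need not have a small Lipschitz constant, because nearby points may be separated by the boundary. The next lemma removes this difficulty. It is what makes our limits achronal.

\begin{lemma}\label{lem-lip}
Let $S\subset\R^n$ be the image of a closed immersed hypersurface, and let $0<\e<1$. There is a smooth connected open set $V$, with bounded complement and $\overline V\cap S=\emptyset$, such that $|\p V|\le C\e^{1-n}|S|$ and the following holds. Every function that is locally $L$-Lipschitz on $\R^n\setminus S$ is $(1+16\e)L$-Lipschitz on $\overline V$.
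\end{lemma}

\begin{proof}
Let $\theta=c\,\e^{n-1}$, with $c=c(n)$ small. Let $K$ be the set of $y$ such that $|S\cap\overline B_r(y)|\ge\theta r^{n-1}$ for some $r>0$. It is compact and contains $S$. By the Vitali covering lemma it is covered by finitely many balls $B_{r_i}(y_i)$ with $\sum r_i^{n-1}\le C|S|/\theta$. Take a sum of cutoff functions equal to $1$ on these balls and supported in their doubles. By the coarea formula, one of its regular level sets encloses $K$ and has area at most $C|S|/\theta$. Let $V$ be the unbounded component of the complement of that level set.

Let $T$ be locally $L$-Lipschitz off $S$, and let $y\notin K$. By Crofton's formula, the proportion of pairs of points of $B_r(y)$ whose segment meets $S$ is at most $C\theta\le2^{-n-2}$. So there is $p_r\in B_r(y)\setminus S$ such that $|T-T(p_r)|\le2Lr$ on all but a proportion $2^{-n-2}$ of $B_r(y)$. The good sets for $r$ and $r/2$ intersect, so $|T(p_r)-T(p_{r/2})|\le3Lr$. Summing over dyadic radii gives $|T(p_r)-T(y)|\le6Lr$. Therefore
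\[
|T-T(y)|\le8Lr\quad\text{on at least three quarters of }B_r(y).
\]

Now let $y,y'\notin K$, $d=|y-y'|$ and $r=\e d$. The segments $[p,p+y'-y]$ with $p\in B_r(y)$ lie in $B_{2d}(y)$. Projecting $S\cap B_{2d}(y)$ along $y'-y$ shows that the proportion of them meeting $S$ is at most $C\theta\e^{1-n}<\frac12$. So one of these segments misses $S$ and has both endpoints in the good sets. This gives $|T(y)-T(y')|\le L(d+16r)$.
\end{proof}

\begin{prop}\label{prop-core}
Let $(N,\bg,X,Q,\beta)$ be reduced with energy at most $\fe$, where $\beta,\fe>0$. Let $0<\e<\e(n)$, and let $f$ be a Lipschitz function with $|df|_{\bg}\le1+\e$. Then there are a closed connected region $G\subset N\setminus\p N$, with smooth compact boundary and containing a neighborhood of infinity, and a diffeomorphism $\Phi:G\to\overline V$ onto the closure of an open set $V\subset\R^n$, such that:
\begin{enumerate}[(i)]
\item $|\Phi^*\delta-\bg|\le C\e\,\bg$;
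\item $|\p V|\le C(\e^{-n}\fe)^{\frac{n-1}{n-2}}$ and $\vol(\R^n\setminus V)\le C(\e^{-n}\fe)^{\frac n{n-2}}$;
\item $\int_G(|\nabla^2\Phi|^2+Q)\,dV_{\bg}\le C\fe$;
\item $f=T\circ\Phi$ on $G$, for some $T:\R^n\to\R$ with $\Lip T<1$.
\end{enumerate}
Moreover $G\subset G_\e$ and $\Phi=(1+C\e)w$.
\end{prop}

\begin{proof}
Take $t$ from Lemma \ref{lem-level} and put $S=w(\p G_t)$. Let $V_0$ be the unbounded component of $\R^n\setminus S$. Over $V_0$, the map $w|_{G_t}$ is a proper local diffeomorphism, hence a covering. It has one sheet near infinity, so it has an inverse $w^{-1}:V_0\to G_t$.

The function equal to $f\circ w^{-1}$ on $V_0$, and to zero on the other components of $\R^n\setminus S$, is locally $(1+C\e)$-Lipschitz. Let $V_1$ be the set given by Lemma \ref{lem-lip}. Then $\overline V_1\subset V_0$. Put $G=w^{-1}(\overline V_1)$ and $\Phi=(1+C\e)w$, with $C$ so large that $f\circ\Phi^{-1}$ has Lipschitz constant less than $1$. Extend it to $T$ on $\R^n$ with the same constant.

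Statements (i) and (iii) follow from Lemma \ref{lem-coord}. For (ii), we have
\[
|\p V|\le C\e^{1-n}(\e^{-2}\fe)^{\frac{n-1}{n-2}}=C(\e^{-n}\fe)^{\frac{n-1}{n-2}},
\]
and the volume bound follows from the isoperimetric inequality.
\end{proof}

\section{Proof of the main results}\label{S5}

The graph of a function $T$ with $|DT|<1$ in $\R^{n,1}$ has metric $\delta-dT^2$. Its second fundamental form, divided by its Lorentz factor $(1-|DT|^2)^{-1/2}$, is $D^2T$. For a map $F=(f,\Phi)$ from an initial data set to $\R^{n,1}$, the corresponding factor is $W=\sqrt{1+|df|_g^2}$. We therefore compare $k/W$ with $\Phi^*D^2T$.

We now give the precise form of Theorem \ref{thm-intro1}.

\begin{thm}\label{thm-global}
For $3\le n\le7$ there are constants $C_n,\e_n>0$ with the following property. Let $(M,g,k)$ be asymptotically flat and satisfy the dominant energy condition. Let $a\in\R^n$, $0<\e<\e_n$, and
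\[
\fe>\sqrt{1+|a|^2}\,E-a\cdot P .
\]
Then there are a closed connected region $G\subset M$, with smooth compact boundary and containing a neighborhood of infinity, a function $T:\R^n\to\R$ with $\Lip T<1$, and a smooth embedding $F=(f,\Phi):G\to\R^{n,1}$ into the graph of $T$, such that:
\begin{enumerate}[(i)]
\item $|F^*\eta-g|\le\e\,\Phi^*\delta$ as quadratic forms;
\item $|\p G|_g+|\p\Phi(G)|\le C_n(\e^{-n}\fe)^{\frac{n-1}{n-2}}$ and $\vol(\R^n\setminus\Phi(G))\le C_n(\e^{-n}\fe)^{\frac n{n-2}}$;
\item $\displaystyle\int_G\big|W^{-1}k-\Phi^*D^2T\big|^2\le C_n\fe$, with the norm and volume form of $\Phi^*\delta$.
\end{enumerate}
In particular, this holds for every $\fe>\sqrt{E^2-|P|^2}$, with a suitable $a$.
\end{thm}

\begin{proof}
Suppose first that the dominant energy condition is strict. Let $f$ be given by Proposition \ref{prop-boost}. By Lemmas \ref{lem-energy} and \ref{lem-cyl}, the truncated Jang graph is reduced with energy at most $\fe$. Apply Proposition \ref{prop-core} to it, with $\e/C$ in place of $\e$. Since $F^*\eta-g=\Phi^*\delta-\bg$ and $g\le\bg$, we obtain (i) and (ii).

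The connections of $\bg$ and $\Phi^*\delta$ differ by at most $C|\nabla^2_{\bg}\Phi|$. Also $|df|_{\bg}<1$ and $\nabla_{\bg}^2f=h/W$. Hence
\begin{equation}\label{eq-second}
\big|W^{-1}k-\Phi^*D^2T\big|_{\bg}\le|h-k|_{\bg}+C|\nabla^2_{\bg}\Phi|\le\sqrt Q+C|\nabla^2_{\bg}\Phi| ,
\end{equation}
and (iii) follows.

In general we use the density theorem \cite[Theorem 18]{EHLS}. For each $\vartheta>0$ it provides asymptotically flat data $(g',k')$ satisfying the strict condition, with
\[
|g'-g|\le\vartheta g,\qquad\|k'-k\|_{L^2(g)}\le\vartheta,\qquad|E'-E|+|P'-P|\le\vartheta .
\]
Apply the first case to these data, with $\e/2$ in place of $\e$. For small $\vartheta$, (i) and (ii) follow for $g$. Every $2$-tensor $A$ satisfies $W'^{-2}|A|^2_{\bg'}\,dV_{\bg'}\le|A|^2_{g'}\,dV_{g'}$, and $|W'/W-1|\le\vartheta$. So replacing $k'/W'$ by $k/W$ changes the $L^2$ norm in (iii) by at most $C\vartheta(1+\|k\|_{L^2})$, which is negligible for small $\vartheta$.

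Finally, $E\ge|P|$ by \cite{EHLS}, so the infimum of $\sqrt{1+|a|^2}\,E-a\cdot P$ over $a$ is $\sqrt{E^2-|P|^2}$.
\end{proof}

Theorem \ref{thm-intro1} follows on choosing $\fe_j\to0$ above the rest masses, and $\e_j\to0$ with $\e_j^{-n}\fe_j\to0$.

Recall that the flat distance \cite{FF} between integral currents $T_1$ and $T_2$ in $\R\times\R^3$ is the infimum of $\mathbf M(A)+\mathbf M(B)$ over all decompositions $T_1-T_2=A+\p B$, where $\mathbf M$ is Euclidean mass. The precise form of Theorem \ref{thm-intro2} is as follows.

\begin{thm}\label{thm-ql}
Fix $(\Sigma,\sigma)$, $\tau$ and $U$ as in Section \ref{S2}. Let $(\Omega_j,g_j,k_j)$ be compact three-dimensional initial data sets satisfying the dominant energy condition, with untrapped boundary $(\Sigma,\sigma)$. Suppose that either $\tau$ is admissible for every $j$, or $\tau=0$. If the energies $E_j=E_{WY}(\tau)$ tend to zero, then there are compact regions $G_j\subset\Omega_j$, functions $T_j:\R^3\to\R$ with $\Lip T_j<1$, and embeddings $F_j=(f_j,\Phi_j)$ of $G_j$ into the graph of $T_j$, such that:
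\begin{enumerate}[(i)]
\item $|\p G_j\setminus\Sigma|_{g_j}\to0$ and $|\Sigma\setminus G_j|_\sigma\to0$;
\item $|F_j^*\eta-g_j|\le o(1)\,\Phi_j^*\delta$ and $\int_{G_j}|W_j^{-1}k_j-\Phi_j^*D^2T_j|^2\to0$;
\item $\vol(\Phi_j(G_j)\,\triangle\,U)\to0$, and hence $\vol_{g_j+df_j^2}(G_j)\to\vol(U)$;
\item a subsequence of $F_j(G_j)$ converges in the flat distance to the graph of a $1$-Lipschitz function $T$ on $U$ with $T=\tau$ on $\p U$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\fe_j=|E_j|+1/j$, and choose $\e_j\to0$ with $\e_j^{-3}\fe_j\to0$. We omit the index $j$ until Step 3.

\emph{Step 1: the Jang graph.} If $\tau$ is admissible, let $f$ be the given solution on $\Omega$.

If $\tau=0$, we first make the energy condition strict. Solve $\Delta z+\kappa\sqrt{1+|dz|^2}=0$ with $z=0$ on $\Sigma$, where $\kappa=1+\sup|k|$ (see \cite[Theorems 10.3 and 15.10]{GT}). For small $s>0$ put $\omega=1+sz$, $g'=\omega^4g$ and $k'=\omega^2k$. Then
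\[
\omega^4\mu'=\mu-4\Delta\omega/\omega,\qquad\omega^4|J'|_{g'}=\big|J+4k(\nabla\log\omega,\cdot)\big|_g ,
\]
so $\mu'>|J'|$. The boundary metric is unchanged, and $(g',k')\to(g,k)$ smoothly as $s\to0$. As in the previous proof, we may work with $(g',k')$. Let $f$ be given by Theorem \ref{thm-Jang} with zero boundary values, taking for $N'$ a collar of $\Sigma$.

In both cases $\bg$ induces $\hat\sigma$ on $\Sigma$, $\HH>0$, and $\int_{\p U}(\hat H-\HH)<8\pi\fe$.

\emph{Step 2: gluing.} Attach $(\R^3\setminus U,g_u)$ from Theorem \ref{thm-ST} to the truncated graph $N_L$ along $\Sigma$. Call the result $(N,\bg)$. On the exterior set $X=0$, $Q=0$ and $f=\tau\circ\pi$, where $\pi$ is the nearest point projection to $\p U$. Since $\hat\sigma_r\ge\hat\sigma>d\tau^2$, we have $|df|_{\bg}\le1$ on all of $N$.

The mean curvature of $\Sigma$ drops by $\bar H-\HH=X(\bar\nu)$ across the corner. Miao's smoothing \cite[Proposition 3.1]{Miao} gives metrics $\bg_\xi$ that equal $\bg$ outside a collar of width $\xi$ and converge to it uniformly, with bounded first derivatives. In the collar, $R_{\bg_\xi}$ is a uniformly bounded function plus $2X(\bar\nu)$ times an approximate delta function in the normal variable. After a $C^2$-small perturbation we may take $\bg_\xi$ smooth.

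It follows that the form $B$ of $\bg_\xi$ differs by $o(1)\|\phi\|^2_{H^1(\mathcal C)}$, as $\xi\to0$, from the left side of the inequality in Lemma \ref{lem-cyl} plus $8\int_{\R^3\setminus U}|\nabla\phi|^2$. Here $\mathcal C$ is a fixed collar. By the Sobolev inequality on $N$,
\[
\|\phi\|^2_{H^1(\mathcal C)}\le C(N)\Big(\int_N|\nabla\phi|^2+\phi_\infty^2\Big).
\]
So for any $\fe'>m(g_u)$ and all small $\xi$, $(N,\bg_\xi,0,Q,\beta)$ is reduced with energy at most $\fe'$. Lemma \ref{lem-conf} then shows that $m(g_u)\ge0$. By \eqref{eq-ST} we conclude that $m(g_u)<\fe$ and
\begin{equation}\label{eq-lapse}
\int_{\R^3\setminus U}K_r\,(u+u^{-1}-2)\,dx\le8\pi\fe .
\end{equation}

Apply Proposition \ref{prop-core} to $\bg_\xi$ with $\xi$ small, and let $G_j=G\cap\Omega_j$. The connections of $\bg_\xi$ and $\bg$ differ by $O(\xi^{1/2})$ in $L^2$. So (ii) follows as before, using \eqref{eq-second}. We also have $|\p G|\to0$. If the outward ray from a point of $\Sigma$ is not contained in $G$, then it meets $\p G$. The map $\pi$ is $1$-Lipschitz for $g_u$, so the set of such points has area at most $2|\p G|$. This proves (i). It also shows that the Euclidean volume of $K\setminus G$ tends to zero for every bounded $K\subset\R^3\setminus U$.

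\emph{Step 3: $\Phi_j$ is nearly rigid on the exterior.} By \eqref{eq-lapse}, $u_j\to1$ and $u_j^{-1}\to1$ in $L^1$ on bounded sets. Let $K$ be a closed ball disjoint from $U$. By Lemma \ref{lem-coord} and the Cauchy--Schwarz inequality,
\[
\int_{K\cap\{\zeta_j<1/2\}}|d\zeta_j|_\delta\,dx\le C\fe_j^{1/2}\Big(\int_K(u_j+u_j^{-1})\,dx\Big)^{1/2}.
\]
Since $\fe_j^{1/2}/\e_j\to0$, the coarea formula gives regular values $t_j\in(\e_j,2\e_j)$ such that the Euclidean perimeter of $A_j=K\cap G_{t_j}$ in $K$ tends to zero. As $G\subset G_{t_j}$, we have $\vol(K\setminus A_j)\to0$. On $A_j$, the map $\Phi_j=(1+C\e_j)w_j$ preserves orientation and is an isometry for $g_{u_j}$ up to a factor $1+O(\e_j)$. Hence
\[
\int_{A_j}\operatorname{dist}\big(d\Phi_j,SO(3)\big)\,dx\to0 .
\]

Subtract from each component of $\Phi_j$ its median on $A_j$, truncate at $\pm\Lambda_j$, and extend by zero to $K$. Call the result $Z_j$. If $\Lambda_j\to\infty$ slowly enough, then $|DZ_j|\le C\,dx+\nu_j$ for measures $\nu_j$ with $\nu_j(K)\to0$. By the Poincar\'e inequality $Z_j$ is bounded in $L^1$, so the truncation acts only on a set of vanishing measure.

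The maximal function of $|DZ_j|$ exceeds a fixed constant only on a set of measure at most $C\nu_j(K)$. So $Z_j$ agrees with a uniformly Lipschitz map outside a set of vanishing measure \cite[\S6.6]{EG}. The differentials of these Lipschitz maps approach $SO(3)$ in $L^2$. By the rigidity estimate \cite[Theorem 3.1]{FJM}, the maps are close in $H^1$ to rigid motions.

The motions obtained on overlapping balls agree asymptotically, and $\R^3\setminus U$ is connected. Thus, after composing $\Phi_j$ with a rigid motion and changing $T_j$ accordingly,
\begin{equation}\label{eq-rigid}
\Phi_j\to\mathrm{id}\quad\text{and}\quad d\Phi_j\to I\quad\text{locally in measure on }\R^3\setminus U .
\end{equation}

\emph{Step 4: the image.} Fix $s>0$. Let $\chi=\chi(r)$ be a smooth cutoff function on $\R^3$, equal to $1$ for $r\le s/2$ and to $0$ for $r\ge s$. Regard it also as a function on $N$, equal to $1$ on $N_L$. Let $\chi_j=\chi\circ\Phi_j^{-1}$ on $\Phi_j(G)$ and $\chi_j=0$ elsewhere. Then $\chi_j$ has compact support.

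The singular part of $D\chi_j$ has mass at most $|\p\Phi_j(G)|\to0$. Its absolutely continuous part is the push-forward under $\Phi_j$ of $\operatorname{cof}(d\Phi_j)\nabla\chi\,dx$, restricted to $G$. This density involves only derivatives tangent to the level sets of $r$, so it is uniformly bounded. By \eqref{eq-rigid}, $D\chi_j\to D\chi$ weakly, and the measures $|D\chi_j|$ are tight. Compactness in $BV$, together with the Sobolev inequality on $\R^3$ and outside a large ball, gives $\chi_j\to\chi$ in $L^{3/2}(\R^3)$.

Let $D_j=\Phi_j(G_j)$. Then $\chi_j=1$ on $D_j$. The set $\{\chi_j>0\}\setminus D_j$ has volume at most $2\int_{\{0<r<s\}}u_j\,dx$, which is $O(s)+o(1)$. Hence $\limsup_j\vol(D_j\triangle U)=O(s)$. Letting $s\to0$ proves (iii).

Finally, $T_j\circ\Phi_j=\tau\circ\pi$ on the exterior part of $G$, and $\Lip T_j<1$. By \eqref{eq-rigid}, $T_j\to\tau\circ\pi$ locally uniformly outside $U$. So a subsequence converges uniformly on $U$ to a $1$-Lipschitz function $T$ with $T=\tau$ on $\p U$. The graphs of $T_j$ over $D_j$ and over $U$ differ by a current of mass at most $\sqrt2\vol(D_j\triangle U)$. The graphs of $T_j$ and $T$ over $U$ are at flat distance at most $(\vol(U)+|\p U|)\sup_U|T_j-T|$. This proves (iv).
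\end{proof}

\begin{remark}
The limit in (iv) cannot be pinned down further. For example, every smooth spacelike graph over $U$ with zero boundary values has zero Liu--Yau mass, and such graphs approximate every $1$-Lipschitz graph with these boundary values. If $k_j=0$ and $\tau=0$, then $f_j=0$ by the maximum principle. In that case $F_j(G_j)\to\{0\}\times U$ and $\vol_{g_j}(G_j)\to\vol(U)$.
\end{remark}

\end{document}
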